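\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ce}{c^*_e}
\newcommand{\Zmed}{Z^{\rm med}}

\begin{document}
\title[Front Speeds in Any Dimension]{Reaction-Diffusion Front Speeds in Periodic Flows in Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the speed of pulsating fronts in periodic incompressible flows, in any dimension and up to flow-independent constants. For ignition reactions it is comparable to the mean absolute displacement of a passive tracer in unit time. For any combustion-type reaction that is non-decreasing near zero, it is comparable to an Orlicz-type norm of the displacement, built from the reaction ODE. This extends a two-dimensional theorem of Zlato\v s, whose formulation in terms of the effective diffusivity fails in higher dimensions. We also characterize the flows that speed up ignition fronts, and construct a symmetric three-dimensional flow that speeds up KPP fronts but not ignition fronts.
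\end{abstract}

\maketitle

\section{Introduction and the Main Results}\label{S1}

Stirring a reacting mixture can make a front travel much faster than it does in a fluid at rest. One would like to know which property of the flow decides by how much. For periodic flows in the plane, Zlato\v s \cite{Z3} proved that it is the effective diffusivity. He also showed that this is no longer so in three dimensions. In this paper we find the quantity that takes its place.

We study the equation
\begin{equation}\label{1.1}
T_t+u(x)\cdot\nabla T=\Delta T+f(T)
\end{equation}
for $T(t,x)\in[0,1]$ on $\R\times\R^d$, $d\ge2$, under the hypotheses of \cite{Z3}. A {\it flow} is a 1-periodic, divergence-free, mean-zero vector field $u\in C^{1,\delta}(\R^d)$. A {\it combustion-type reaction} is a function $f\in C^{1,\delta}([0,1])$ that vanishes on $[0,\theta]\cup\{1\}$ for some $\theta\in[0,1)$, is positive on $(\theta,1)$, and is non-increasing near $1$. It is an {\it ignition} reaction if $\theta>0$, a {\it positive} one if $\theta=0$, and {\it KPP} if in addition $f(s)\le f'(0)s$. The exponent $\delta>0$ is arbitrary.

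A {\it pulsating front} with speed $c>0$ in the direction of a unit vector $e$ is a solution
\begin{equation}\label{1.2}
T(t,x)=V\Big(t-\frac{x\cdot e}c,\,x\Big),
\end{equation}
where $V:\R\times\T^d\to[0,1]$ satisfies $V(-\infty,\cdot)=0$ and $V(\infty,\cdot)=1$ uniformly. We use the following facts from \cite{BH,Xin}. For ignition $f$, a front exists for exactly one speed $\ce(u,f)$, and it has $T_t>0$. For positive $f$, fronts exist for all $c$ starting from a minimal speed $\ce(u,f)$. The speed $\ce(u,f)$ is non-decreasing in $f$. Finally, let $\vartheta$ be smooth and non-decreasing, with $\vartheta^{-1}(0)=(-\infty,1]$ and $\vartheta=1$ on $[2,\infty)$. Then for positive $f$,
\begin{equation}\label{1.3}
\ce(u,f)=\lim_{j\to\infty}\ce(u,f_j),\qquad f_j(s)\equiv f(s)\vartheta(js).
\end{equation}

The {\it effective diffusivity} is $D_e(u)\equiv1+\|\nabla\chi_e\|_{L^2(\T^d)}^2$, where $\chi_e$ is the mean-zero solution of $-\Delta\chi_e+u\cdot\nabla\chi_e=u\cdot e$ on $\T^d$. The main theorem of \cite{Z3} states that if $d=2$, then
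\begin{equation}\label{1.4}
C_1(f)\sqrt{D_e(u)}\le\ce(u,f)\le C_2(f)\sqrt{D_e(u)}
\end{equation}
for all $u$ and $e$. For KPP reactions this is due to Ryzhik and Zlato\v s \cite{RZ}, following Novikov and Ryzhik \cite{NR}. When $d\ge3$, both inequalities fail for KPP reactions \cite[Theorem 5.1]{Z3}. In those dimensions the KPP speed is still given by a linear eigenvalue problem \cite{BHN}, which has been used to study strong flows \cite{RZ,Z2}. For other reactions there is a nonlinear min-max formula \cite{ES}, and Hamel and Zlato\v s \cite{HZ} found the asymptotics in strong shear flows (see also \cite{KR}). We know of no flow-independent two-sided estimate for ignition reactions in $d\ge3$.

Our estimates involve the tracer
\[
dX_t=\sqrt2\,dB_t-u(X_t)\,dt,\qquad X_0\text{ uniformly distributed in }Q\equiv[-\tfrac12,\tfrac12]^d,
\]
with $B_t$ an independent standard Brownian motion. Since $X_t$ follows the fluid backwards in time, the displacement of the fluid in direction $e$ is $Z_t\equiv(X_0-X_t)\cdot e$. Let
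\[
\ell_e(u)\equiv\E|Z_1|.
\]

\begin{theorem}\label{T.1.1}
Let $d\ge2$ and let $f$ be an ignition reaction. There is $C=C(d,f)$ such that for any flow $u$ and any unit vector $e$,
\begin{equation}\label{1.5}
C^{-1}\ell_e(u)\le\ce(u,f)\le C\,\ell_e(u).
\end{equation}
The lower bound holds for all combustion-type reactions.
\end{theorem}

{\it Remarks.} 1. The number $D_e(u)$ is comparable to $\E Z_1^2$ (Lemma \ref{L.2.2}). So what is needed to pass from \eqref{1.4} to any dimension is to replace the second moment of $Z_1$ by the first.
\smallskip

2. The speeds of all ignition reactions are thus comparable, uniformly in the flow. So are the ignition speeds in the directions $e$ and $-e$. The latter is false for KPP reactions when $d\ge3$ \cite[Section 5]{Z3}.
\smallskip

For positive reactions, a little heat carried far ahead can start a new flame, so rare long displacements matter. Let $S_r(s)$ be the value at time $r$ of the solution of $y'=f(y)$ with $y(0)=s$. For a real random variable $Z$ we define
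\begin{equation}\label{1.6}
\|Z\|_f\equiv\inf\bigg\{c>0\ \bigg|\ \E\int_0^{Z_+/c}S_r(s)\,dr\le s\ \text{ for all }s\in(0,1)\bigg\}.
\end{equation}
Lemma \ref{L.2.3} shows that $\|Z\|_f$ is comparable to
\[
\begin{array}{ll}
\E Z_+&\text{for ignition }f,\\[3pt]
\|Z\|_{q,\infty}\equiv\sup_{r>0}r\,\Prob(Z>r)^{1/q},\ \ q=\frac p{p-1},\quad&\text{if $f(s)$ is comparable to $s^p$ near $0$, $p>1$},\\[3pt]
\|Z\|_{\exp}\equiv\inf\{c>0\,|\,\E e^{Z_+/c}\le2\}&\text{if }f'(0)>0.
\end{array}
\]

We also want to discount brief excursions of the tracer, so we allow its position to be read off from a piece of its path. A {\it marker} is a Borel function $\xi:C([0,1];\R^d)\to\R$ such that $\xi(\omega+k)=\xi(\omega)+k\cdot e$ for $k\in\Z^d$, and $|\xi(\omega)-\omega(1)\cdot e|\le M(1+\diam\omega([0,1]))$ for some $M$. With $X^j$ denoting the path $[0,1]\ni t\mapsto X_{j+t}$, we let
\[
Z^\xi\equiv\xi(X^0)-\xi(X^1).
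\]
For the {\it endpoint marker} $\xi(\omega)=\omega(1)\cdot e$, this has the law of $Z_1$. When $\xi(\omega)$ is the median of the function $t\mapsto\omega(t)\cdot e$ on $[0,1]$, we write $\Zmed$ for $Z^\xi$. Our main result is the following.

\begin{theorem}\label{T.1.2}
Let $d\ge2$ and let $f$ be any combustion-type reaction that is non-decreasing near $0$. There is $C=C(d,f)$ such that for any flow $u$ and any unit vector $e$,
\begin{equation}\label{1.7}
C^{-1}\inf_\xi\|Z^\xi\|_f\le\ce(u,f)\le C\inf_\xi\|Z^\xi\|_f,
\end{equation}
where $\xi$ runs over all markers. Moreover, the infimum can be replaced

(i) by $\|\Zmed\|_f$ if $d\le4$ or $f'(0)=0$;

(ii) by $\|Z_1\|_f$ if $f(s)=O(s^p)$ for some $p>1$ with $p\ge d/2$.
\end{theorem}

{\it Remarks.} 1. In three dimensions the speed is therefore always comparable to $\|\Zmed\|_f$. In the one case not covered by (i), namely $d\ge5$ and $f'(0)>0$, we obtain a marker from a principal eigenfunction.
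\smallskip

2. The hypothesis holds for all ignition reactions, all $f$ with $f'(0)>0$, and power and Arrhenius reactions. By monotonicity in $f$, the theorem extends to any $f$ lying between two positive multiples of a reaction that satisfies it. We do not determine the speed for the remaining reactions, which are positive, have $f'(0)=0$, and oscillate near $0$. The lower bound in Theorem \ref{T.1.1} and Corollary \ref{C.1.3} below do apply to them.
\smallskip

3. The exponent $p/(p-1)$ is known from equations with nonlocal dispersal. There it marks the heaviest tail of the dispersal kernel for which traveling waves exist; see Alfaro and Coville \cite{AC} and Gui and Huan \cite{GH}.
\smallskip

We can now say what remains of \eqref{1.4} in higher dimensions.

\begin{corollary}\label{C.1.3}
Let $d\ge2$ and let $f$ be a combustion-type reaction. The following hold with constants depending only on $d,f,p$.

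(i) If $f(s)=O(s^p)$ for some $p\ge2$, then
\[
\ce(u,f)\le C\,\ell_e(u)^{1-2/p}D_e(u)^{1/p}\le C'\sqrt{D_e(u)}.
\]

(ii) If $\liminf_{s\to0}s^{-p}f(s)>0$ for some $p\in(1,2)$, then
\[
\ce(u,f)+c^*_{-e}(u,f)\ge C^{-1}\ell_e(u)^{1-2/p}D_e(u)^{1/p}\ge C'^{-1}\sqrt{D_e(u)}.
\]
\end{corollary}

{\it Remark.} If $d=2$, then (ii) for $f(s)=s^{3/2}(1-s)$ and the upper bound for KPP reactions from \cite{RZ} give $\ell_e(u)\ge C^{-1}\sqrt{D_e(u)}$. The lower bound in \eqref{1.4}, which is the part proved in \cite{Z3}, then follows from Theorem \ref{T.1.1}.
\smallskip

Next we consider flows $Au$ with large amplitude $A$. In any dimension, $D_e(Au)$ stays bounded as $A\to\infty$ if
\begin{equation}\label{1.8}
u\cdot\nabla\phi=u\cdot e
\end{equation}
has a solution $\phi\in H^1(\T^d)$, and tends to infinity otherwise (see \cite[Proposition 1.2]{RZ}). When $d=2$, the same criterion applies to $\ce(Au,f)$ for all $f$ \cite{Z3}. To state the criterion for ignition reactions in general, let $\Gamma\equiv\R\times Q$. We call $w:\R\times\R^d\to\R$ a {\it barrier} for $u$ if
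\begin{equation}\label{1.9}
w(t+k\cdot e,x+k)=w(t,x)\qquad\text{for all }k\in\Z^d,
\end{equation}
and, with $\nabla$ the gradient in $x$,
\[
u\cdot\nabla w=0,\qquad\int_\Gamma\big(|\nabla w|^2+|w-\one_{\{t>x\cdot e\}}|^2\big)\,dt\,dx<\infty.
\]

\begin{theorem}\label{T.1.4}
Let $d\ge2$, let $u$ be a flow, and let $e$ be a unit vector.

(i) If $u$ has a barrier, then $\sup_A\ell_e(Au)<\infty$. Hence $\sup_A\ce(Au,f)<\infty$ for every ignition reaction $f$.

(ii) If it has none, then $\lim_{A\to\infty}\ce(Au,f)=\infty$ for every combustion-type reaction $f$.
\end{theorem}

In \cite{Z1} it was proved that a two-dimensional flow that is symmetric across $x_1=0$ speeds up ignition fronts in direction $e_1$ exactly when \eqref{1.8} has no $H^1$ solution. Whether the main theorem of that paper extends to higher dimensions was left open there (Remark 4 after its Theorem 1.1). Our last result shows that it does not, and that the exponent $2$ in Corollary \ref{C.1.3} is the true threshold.

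\begin{theorem}\label{T.1.5}
Let $d\ge3$ and $e=e_1$. There is a $C^\infty$ flow $u$, symmetric across $x_1=0$, such that $D_e(Au)\to\infty$ as $A\to\infty$, and

(i) $\ce(Au,f)$ is bounded in $A$ for every ignition reaction;

(ii) $\ce(Au,f)/\sqrt{D_e(Au)}\to0$ if $f(s)=O(s^p)$ for some $p>2$;

(iii) $\ce(Au,f)/\sqrt{D_e(Au)}\to\infty$ if $\liminf_{s\to0}s^{-p}f(s)>0$ for some $p<2$, in particular for KPP reactions.
\end{theorem}

The idea of comparing the front speed with short time displacements of $X_t$ comes from \cite{Z3}. The argument there controls the width of the front using planar topology. We work instead with the time at which each point reaches a given temperature, and control its fluctuations in measure. For the upper bound we build a supersolution on path space.

Section \ref{S2} collects estimates on the tracer. The lower and upper bounds in Theorems \ref{T.1.1} and \ref{T.1.2} are proved in Sections \ref{S3} and \ref{S4}. Section \ref{S5} contains the proofs of Corollary \ref{C.1.3} and Theorem \ref{T.1.4}, and Section \ref{S6} that of Theorem \ref{T.1.5}.

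\section{Tracer Displacements in Periodic Flows}\label{S2}

In Sections \ref{S2}--\ref{S4}, constants $C$ never depend on $u$ or $e$. We let $L\ge1$ be a Lipschitz constant for $f$, and $\E_x$ the expectation given $X_0=x$. Since $u$ is incompressible, $X_t$ mod $\Z^d$ is stationary. Since $u$ also has mean zero, $\E Z_t=0$ and $\E Z^\xi=0$.

The function $\psi(t,x)=\E_x\psi_0(X_t)$ solves $\psi_t+u\cdot\nabla\psi=\Delta\psi$. On $\T^d$ it obeys the identity $\frac d{dt}\|\psi\|_2^2=-2\|\nabla\psi\|_2^2$, in which $u$ does not appear. Nash's argument \cite{Nash} (see also \cite[Lemma 5.6]{CKRZ}) therefore gives $C_0=C_0(d)\ge1$ such that
\begin{equation}\label{2.1}
\text{given }X_0=x,\text{ the density of }X_2\text{ mod }\Z^d\text{ is at most }C_0.
\end{equation}
The same identity limits the time spent in small sets.

\begin{lemma}\label{L.2.1}
Let $n>2$ be a real number with $n\ge d$. There is $C=C(d,n)$ such that for any Borel $E\subseteq\T^d$,
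\[
\Prob\Big(\int_0^1\one_E(X_t)\,dt>\frac14\Big)\le\exp\big(1-C^{-1}|E|^{-2/n}\big).
\]
\end{lemma}

\begin{proof}
We may assume $|E|>0$. The H\"older and Sobolev inequalities give $\lambda\int_E\psi^2\le\|\nabla\psi\|_2^2+\|\psi\|_2^2$ with $\lambda=C^{-1}|E|^{-2/n}$. So the solution of $\psi_t+u\cdot\nabla\psi=\Delta\psi+\lambda\one_E\psi$ with $\psi(0,\cdot)=1$ has $\|\psi(1,\cdot)\|_2\le\exp(1)$. By the Feynman--Kac formula, $\E\exp(\lambda\int_0^1\one_E(X_t)dt)\le\exp(1)$. Now use Chebyshev's inequality.
\end{proof}

The second claim below is proved by the covariance argument of \cite[Lemma 2.2]{Z3}.

\begin{lemma}\label{L.2.2}
We have $\E Z_1^2\le4D_e(u)$, and $D_e(u)\le3\,\E(Z^\xi)^2$ for every marker $\xi$.
\end{lemma}

\begin{proof}
By It\^o's formula, $Z_t-\chi_e(X_0)+\chi_e(X_t)$ is a martingale with variance $2tD_e(u)$. Since $\|\chi_e\|_2\le(2\pi)^{-1}\sqrt{D_e(u)}$, we obtain the first claim, and also $\E Z_t^2/t\to2D_e(u)$ as $t\to\infty$.

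The variables $Y_j\equiv\xi(X^j)-\xi(X^{j+1})$ are stationary with mean zero, and $Y_j$ depends only on the path during $[j,j+2]$. Mean-zero $\psi$ decay in $L^2(\T^d)$ at the rate $4\pi^2$, so the Markov property gives $|\E Y_0Y_j|\le\exp(-4\pi^2(j-2))\E Y_0^2$ for $j\ge2$. Hence $\E(Y_0+\dots+Y_{N-1})^2\le6N\E Y_0^2$. As $Y_0+\dots+Y_{N-1}-Z_N$ is bounded in $L^2$ uniformly in $N$, the second claim follows.
\end{proof}

Let $t_f(s,\sigma)\equiv\int_s^\sigma dy/f(y)\in[0,\infty]$ be the time the reaction needs to raise the temperature from $s$ to $\sigma$. Define
\begin{equation}\label{2.2}
\Phi_s(z)\equiv\frac1s\int_0^{z_+}S_r(s)\,dr=z_++\frac1s\int_s^1\big(z-t_f(s,\sigma)\big)_+\,d\sigma .
\end{equation}
The condition in \eqref{1.6} then reads $\sup_s\E\Phi_s(Z/c)\le1$. Each $\Phi_s$ is convex and non-decreasing, with $\Phi_s(0)=0$. So $\|\cdot\|_f$ is monotone, positively homogeneous, and subadditive. Moreover, $\sup_s\E\Phi_s(Z/c)\le M$ with $M\ge1$ implies $\|Z\|_f\le Mc$.

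\begin{lemma}\label{L.2.3}
We have $\E Z_+\le\|Z\|_f\le L\|Z\|_{\exp}$. Moreover, with $p>1$ and $q=\frac p{p-1}$:

(i) if $f$ is an ignition reaction, then $\|Z\|_f\le\theta^{-1}\E Z_+$;

(ii) if $f(s)=O(s^p)$, then $\|Z\|_f\le C\|Z\|_{q,\infty}$;

(iii) if $\liminf_{s\to0}s^{-p}f(s)>0$, then $\|Z\|_{q,\infty}\le C\|Z\|_f$;

(iv) if $f'(0)>0$, then $\|Z\|_{\exp}\le C\|Z\|_f$.
\end{lemma}

\begin{proof}
The first claim follows from $s\le S_r(s)\le e^{Lr}s$, and (i) from $S_r(s)\le s/\theta$. In (ii) we have $t_f(s,\sigma)\ge s^{1-p}/C$ for $\sigma\ge2s$. So $\|Z\|_{q,\infty}\le1$ and $(p-1)(q-1)=1$ give
\[
\E\Phi_s(Z)\le2\E Z_++s^{-1}\E(Z-s^{1-p}/C)_+\le C'.
\]
In (iii) we have $t_f(s,\frac12)\le Cs^{1-p}$. So for $s\le\frac14$, the bound $\E\Phi_s(Z)\le1$ gives $\E(Z-Cs^{1-p})_+\le4s$, and then $\Prob(Z>2Cs^{1-p})\le C's^p$. Finally, (iv) follows from Fatou's lemma, since $S_r(s)/s\to e^{f'(0)r}$ as $s\to0$.
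\end{proof}

\section{Lower Bounds on the Front Speed}\label{S3}

In the next two lemmas $f$ is an ignition reaction, and $T$ is its front \eqref{1.2}, with speed $c$. The substitution $\tau=t-x\cdot e/c$ identifies $\Gamma$ with $\R\times\T^d$ and preserves measure. For $s\in(0,1)$ we define $h_s\in C(\T^d)$ and $H(s)$ by
\[
V(h_s(x),x)=s,\qquad H(s)\equiv\int_{\T^d}h_s\,dx.
\]
Thus $H(s')-H(s)$ is the measure of $\{s<T<s'\}\cap\Gamma$.

The first two estimates below are level-by-level versions of \cite[(3.3), (3.4)]{Z3}. The third is a form of Doob's upcrossing inequality.

\begin{lemma}\label{L.3.1}
For any non-increasing $b:[0,1]\to[0,\infty)$, any $s\in(0,1)$, and any $t>0$,
\begin{gather}
\int_\Gamma b(T)f(T)\le\int_0^1b(y)\,dy,\qquad\int_{\Gamma\cap\{T<s\}}|\nabla T|^2\le\frac{s^2}2,\label{3.1}\\
\int_s^1\E\Big(\frac{Z_t}c-t+h_s(X_0)-h_\sigma(X_t)\Big)_+d\sigma\le ts.\label{3.2}
\end{gather}
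\end{lemma}

\begin{proof}
For functions $F$ on $\R\times\T^d$ let $P_tF(\tau,x)\equiv\E_xF(\tau-t+Z_t/c,X_t)$. By stationarity, $P_t$ preserves integrals of non-negative functions. Also, $P_tV\le V$ because $f\ge0$.

Let $\beta$ be Lipschitz, concave, and non-decreasing, with $\beta(0)=0$. Then $\beta(V)-P_t\beta(V)\ge0$ by Jensen's inequality. With $\rho\equiv t-Z_t/c$, stationarity gives
\[
\int_{-N}^N\int_{\T^d}\big(\beta(V)-P_t\beta(V)\big)\,dx\,d\tau=\E\bigg(\int_{N-\rho}^N-\int_{-N-\rho}^{-N}\bigg)\beta(V(\tau,X_t))\,d\tau .
\]
The quantity under the expectation is bounded by $2\beta(1)|\rho|$ and tends to $\beta(1)\rho$ as $N\to\infty$. Since $\E\rho=t$, we get
\begin{equation}\label{3.3}
\int_{\R\times\T^d}\big(\beta(V)-P_t\beta(V)\big)=t\beta(1).
\end{equation}

For smooth $\beta$, It\^o's formula gives $\beta(V)-P_t\beta(V)=\int_0^tP_rF\,dr$, where $F\equiv\beta'(T)f(T)-\beta''(T)|\nabla T|^2\ge0$. Hence $\int_\Gamma F=\beta(1)$. Letting $\beta'$ approximate $b$, respectively $(s-y)_+$, proves \eqref{3.1}.

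Now take $\beta(y)=\min\{y,s\}$. At points where $V\le s$ we have
\[
P_t(V-s)_+=P_tV-P_t\beta(V)\le\beta(V)-P_t\beta(V).
\]
By \eqref{3.3}, the integral of $P_t(V-s)_+$ over $\{V\le s\}$ is at most $ts$. Writing $(V-s)_+=\int_s^1\one_{\{\tau>h_\sigma(x)\}}d\sigma$ shows that this integral is the left side of \eqref{3.2}.
\end{proof}

\begin{lemma}\label{L.3.2}
Assume that $f\ge m>0$ on $[s_1,s_2]$, where $0<s_1<s_2<1$, and let $n>2$ and $n\ge d$. The following hold with $C=C(d,n,m,s_1,s_2)$.

(i) There is $a\in\R$ with $\int_{\T^d}(|h_{s_1}-a|+|h_{s_2}-a|)\,dx\le C$.

(ii) $\E|Z_t|\le Cc$ for $t\in[0,2]$, and $\E|\Zmed|\le Cc$.

(iii) For all $s\in(0,\frac12)$ and $r>0$,
\[
|\{h_s>H(2s)+r\}|+|\{h_{2s}<H(s)-r\}|\le Cr^{-n/(n-2)}.
\]
\end{lemma}

\begin{proof}
Let $(s,s')$ be either $(s_1,s_2)$ or a pair $(s,2s)$, and let
\[
v\equiv\min\{(T-s)_+,s'-s\}/(s'-s).
\]
In both cases $\|\nabla v\|_{L^2(\Gamma)}\le C$ by \eqref{3.1}. Also, \eqref{3.1} with $b=1$ gives $H(s_2)-H(s_1)\le1/m$. For the first pair, \eqref{1.2} and periodicity of $V$ yield
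\[
\frac1c=-\int_\Gamma e\cdot\nabla v\le\big(H(s_2)-H(s_1)\big)^{1/2}\|\nabla v\|_{L^2(\Gamma)}\le C.
\]
(This type of bound goes back to \cite{CKOR}.) In particular, $|x\cdot e|/c\le C$ on $Q$.

Now consider either pair. The average of $v(t,\cdot)$ over $Q$ is continuous and non-decreasing, and goes from $0$ to $1$. Choose a time $a$ at which it equals $\frac12$. For $t\ge a$, the Sobolev--Poincar\'e inequality on $Q$ gives
\[
|\{x\in Q\,|\,T(t,x)\le s\}|^{(n-2)/n}\le C\|\nabla v(t,\cdot)\|_{L^2(Q)}^2.
\]
The left side is non-increasing in $t$, so integration over $[a,a+r]$ bounds its value at $t=a+r$ by $C/r$. The same argument applies to $\{T\ge s'\}$ and $t\le a$. Since $|x\cdot e|/c\le C$, we conclude that
\begin{equation}\label{3.4}
|\{h_s>a+r\}|+|\{h_{s'}<a-r\}|\le Cr^{-n/(n-2)}\qquad\text{for all }r>0.
\end{equation}
The exponent exceeds $1$, so $\int_{\T^d}\big((h_s-a)_++(a-h_{s'})_+\big)dx\le C$. For the first pair, this and $\int(h_{s_2}-h_{s_1})\le1/m$ give (i). For the second pair it gives $H(s)-C\le a\le H(2s)+C$, so \eqref{3.4} implies (iii).

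Finally, \eqref{3.2} shows that
\[
\E\big(Z_t/c-t+h_{s_1}(X_0)-h_{s_2}(X_t)\big)_+\le ts_1/(s_2-s_1).
\]
By (i), $\E|Z_t|=2\E(Z_t)_+\le Cc$ for $t\le2$. As $|\Zmed|\le2\int_0^2|Z_t|\,dt$, this proves (ii).
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{T.1.1}]
Apply Lemma \ref{L.3.2}(ii) to a fixed ignition reaction lying below $f$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem \ref{T.1.2}]
Let $Z$ stand for $\Zmed$ in case (i) and for $Z_1$ in case (ii). The argument just given shows
\begin{equation}\label{3.5}
\E Z_+\le C\ce(u,f).
\end{equation}
For ignition $f$ we are done by Lemma \ref{L.2.3}(i). So let $f$ be positive and non-decreasing on $[0,s_*]$, with $s_*\in(0,1)$. It is enough to find $M,C$ such that
\begin{equation}\label{3.6}
\E\Phi_s\Big(\frac Z{M\ce(u,f)}\Big)\le C\qquad\text{for all }s\in(0,1).
\end{equation}
For $s>s_*/16$ this follows from \eqref{3.5} and $\Phi_s(z)\le z_+/s$.

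Fix $s\le s_*/16$. Let $T$ be the front for an ignition reaction that is at most $f$ and equals $f$ on $[s,1]$. Its speed $c$ is at most $\ce(u,f)$. Lemma \ref{L.3.2} applies with $[s_1,s_2]=[s_*/2,s_*]$, so its constants do not depend on $s$.

Let $\sigma\in[8s,s_*]$. The function $b(y)=\one_{\{y<\sigma\}}/f(\max\{y,2s\})$ is non-increasing, so \eqref{3.1} gives
\begin{equation}\label{3.7}
H(\sigma)-H(2s)\le\frac{2s}{f(2s)}+t_f(2s,\sigma)\le2t_f(s,\sigma).
\end{equation}
For $0\le t\le t'\le2$ let
\[
Y(t,t',\sigma)\equiv\frac{Z_{t'}-Z_t}c-(t'-t)+h_{4s}(X_t)-h_{\sigma/2}(X_{t'}).
\]
By stationarity and \eqref{3.2} at the level $4s$,
\begin{equation}\label{3.8}
\int_{8s}^{s_*}\E\,Y(t,t',\sigma)_+\,d\sigma\le16s.
\end{equation}
We next introduce random variables $R_0$ and $R_1=R_1(\sigma)$ that measure how far the last two terms of $Y$ are from their typical values.

{\it The median.} Let $R_0$ be the least $r\ge0$ such that $X_t$ spends time at most $\frac14$ in $\{h_{4s}<H(2s)-r\}$ during $[0,1]$. Let $R_1$ be the least $r\ge0$ such that it spends time at most $\frac14$ in $\{h_{\sigma/2}>H(\sigma)+r\}$ during $[1,2]$. On at least half of $[0,1]$, the function $X_t\cdot e$ is no smaller than its median there. On at least half of $[1,2]$, it is no larger than its median there. By \eqref{3.7}, the inequality
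\begin{equation}\label{3.9}
Y(t,t',\sigma)\ge Z/c-2-2t_f(s,\sigma)-R_0-R_1
\end{equation}
therefore holds on a set of $(t,t')\in[0,1]\times[1,2]$ of measure at least $\frac1{16}$. Lemmas \ref{L.2.1} and \ref{L.3.2}(iii) with $n=\max\{d,4\}$ give
\begin{equation}\label{3.10}
\Prob(R_i>r)\le C\exp\big(-C^{-1}r^{2/(n-2)}\big),\qquad i=0,1.
\end{equation}

{\it The endpoint.} Let $R_0\equiv(H(2s)-h_{4s}(X_0))_+$ and $R_1\equiv(h_{\sigma/2}(X_1)-H(\sigma))_+$. Then \eqref{3.9} holds for $(t,t')=(0,1)$. Lemma \ref{L.3.2}(iii) with $n=2p$ gives
\begin{equation}\label{3.11}
\E(R_i-r)_+\le Cr^{-1/(p-1)},\qquad i=0,1.
\end{equation}

In both cases, \eqref{3.8} and \eqref{3.9} yield
\begin{equation}\label{3.12}
\int_{8s}^{s_*}\E\big(Z/c-2-2t_f(s,\sigma)-R_0-R_1\big)_+d\sigma\le256s.
\end{equation}
We claim that for some $M_0\ge1$ independent of $s$, $u$, and $e$,
\begin{equation}\label{3.13}
\int_{8s}^{s_*}\E\big(R_i-M_0t_f(s,\sigma)\big)_+d\sigma\le Cs,\qquad i=0,1.
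\end{equation}
Consider first the median with $d\le4$. The tail in \eqref{3.10} is then exponential, and $t_f(s,\sigma)\ge L^{-1}\ln(\sigma/s)$. So the integrand is at most $C(s/\sigma)^2$ when $M_0$ is large. For the median with $f'(0)=0$, the assumption $f\in C^{1,\delta}$ gives $f(y)\le Cy^{1+\delta}$, and hence $t_f(s,\sigma)\ge s^{-\delta}/C$. By \eqref{3.10}, the integrand is at most $Cs$. For the endpoint we have $t_f(s,\sigma)\ge s^{1-p}/C$, and \eqref{3.11} gives the same bound. This proves \eqref{3.13}.

Since $Lt_f(s,\sigma)\ge\ln8>2$, from \eqref{3.12} and \eqref{3.13} we obtain, with $M\equiv2M_0+2+L$,
\[
\int_{8s}^{s_*}\E\big(Z/c-Mt_f(s,\sigma)\big)_+d\sigma\le Cs.
\]
The integrand is non-increasing in $\sigma$. So its integral over $[s_*,1]$ is at most $2/s_*$ times that over $[s_*/2,s_*]$. Its integral over $[s,8s]$ is at most $7s\,\E Z_+/c\le Cs$ by Lemma \ref{L.3.2}(ii). Now \eqref{2.2} and $c\le\ce(u,f)$ give \eqref{3.6}. This settles (i) and (ii), and with them the lower bound in \eqref{1.7} when $f'(0)=0$.

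It remains to find a suitable marker when $f'(0)>0$ and $d$ is arbitrary. Fix a KPP reaction $g\le f$ and let $\mu\equiv g'(0)$. For $\lambda\ge0$, let $\kappa(\lambda)$ be the number for which $\Delta\psi-u\cdot\nabla\psi=\kappa(\lambda)\psi$ has a solution $\psi=e^{-\lambda x\cdot e}\varphi$ with $\varphi$ positive and periodic. The function $\kappa$ is convex, $\kappa(0)=0$, $\kappa(\lambda)\ge\lambda^2$, and
\[
\ce(u,g)=\inf_{\lambda'>0}\frac{\kappa(\lambda')+\mu}{\lambda'}
\]
(see \cite{BH,BHN} and \cite[Section 2]{RZ}). Choose $\lambda$ with $\kappa(\lambda)=\mu$. Considering $\lambda'\le\lambda$ and $\lambda'\ge\lambda$ separately, we see that $\ce(u,f)\ge\ce(u,g)\ge\mu/\lambda$. The marker $\xi(\omega)\equiv-\lambda^{-1}\ln\psi(\omega(1))$ satisfies
\[
\E\exp(\lambda Z^\xi)=\E[\psi(X_2)/\psi(X_1)]=\exp(\mu).
\]
Hence $\|Z^\xi\|_f\le L\|Z^\xi\|_{\exp}\le C/\lambda\le C\ce(u,f)$.
\end{proof}

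\section{The Upper Bound on the Front Speed}\label{S4}

\begin{theorem}\label{T.4.1}
Let $f$ be an ignition reaction with Lipschitz constant $L$ that is non-decreasing on $[0,s_*]$, where $s_*\in(0,1)$. There is $C=C(d,L,s_*)$ such that $\ce(u,f)\le C\|Z^\xi\|_f$ for all $u$, $e$, and all markers $\xi$.
\end{theorem}

Taking $s_*=\theta$ and the endpoint marker, and using Lemma \ref{L.2.3}(i), we get the upper bound in Theorem \ref{T.1.1}. If $f$ is positive and non-decreasing on $[0,s_*]$, then the reactions $f_j$ from \eqref{1.3} are non-decreasing there as well. They are uniformly Lipschitz, and $\|\cdot\|_{f_j}\le\|\cdot\|_f$. So Theorem \ref{T.4.1} and \eqref{1.3} also give all the upper bounds in Theorem \ref{T.1.2}.

\begin{proof}
Let $\eta(\omega)\equiv\xi(\omega)-\omega(1)\cdot e$. All exponential moments of $\eta(X^0)$ are finite, so $\|(|\eta(X^0)|-N)_+\|_{\exp}\to0$ as $N\to\infty$. By truncation and subadditivity, we may therefore assume that $\eta$ is bounded.

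Let $T$ be the front and $c$ its speed. We suppose that $\|Z^\xi\|_f\le\eps c$, and reach a contradiction when $\eps=\eps(d,L,s_*)$ is small enough. Let $\Lambda\equiv e^{3L}$ and $\kappa\equiv6\Lambda$, and define
\[
\zeta_j\equiv\frac{\xi(X^{3j})-\xi(X^{3j+3})}c,\qquad\Sigma_k\equiv\zeta_0+\dots+\zeta_{k-1},\qquad E_k\equiv\{\zeta_0,\dots,\zeta_{k-1}>1\}.
\]
Then $\|\zeta_0\|_f\le3\eps$ by subadditivity.
\smallskip

{\it Step 1: runs of long jumps.} Let $y:\R\to(0,1)$ solve $y'=\kappa f(y)$ with $y(0)=s_*$. It is non-decreasing, and $\inf y>0$ because $f$ is an ignition reaction. Set
\[
I_\tau(z)\equiv\int_0^{z_+}y(\tau+r)\,dr=\kappa^{-1}y(\tau)\,\Phi_{y(\tau)}(\kappa z).
\]
If $9\kappa\eps\le1$, then convexity of $\Phi_s$ gives $\E I_\tau(3\zeta_0)\le9\eps y(\tau)$. For $z>1$, the three numbers $y(\tau)$, $y(\tau+2z)$, and $I_\tau(2z)$ are all at most $I_\tau(3z)$. So the restriction $\nu$ of the law of $\zeta_0$ to $(1,\infty)$ satisfies
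\[
\int d\nu\le9\eps,\qquad\int y(\tau+2z)\,d\nu(z)\le9\eps y(\tau),\qquad\int I_\tau(2z)\,d\nu(z)\le9\eps y(\tau)
\]
for all $\tau$. Since $I_\tau(2z_1+\dots+2z_m)=\sum_{i=1}^mI_{\tau+2z_1+\dots+2z_{i-1}}(2z_i)$, it follows that
\[
\int I_\tau(2z_1+\dots+2z_m)\,d\nu^{\otimes m}\le m(9\eps)^my(\tau).
\]

The time intervals on which $\zeta_j$ and $\zeta_{j+2}$ depend are distance $2$ apart. By \eqref{2.1} and the Markov property, the joint law of $m$ of the $\zeta_j$ with indices of equal parity is at most $C_0^m$ times the product of their laws. Split $\Sigma_k$ into the sums $\Sigma'$ and $\Sigma''$ over even and odd indices. Then $I_\tau(\Sigma_k)\le I_\tau(2\Sigma')+I_\tau(2\Sigma'')$, and each of the two sums is either empty or has at least $k/3$ terms. If $9C_0\eps\le1$, we thus get
\begin{equation}\label{4.1}
\E\big[\one_{E_k}I_\tau(\Sigma_k)\big]\le k(9C_0\eps)^{k/3}y(\tau)\qquad\text{for }k\ge1.
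\end{equation}

{\it Step 2: a one-dimensional profile.} Let $\Psi_0\equiv y/(2\Lambda)$ on $(-\infty,0)$ and $\Psi_0\equiv1$ on $[0,\infty)$. Then $y/(2\Lambda)\le\Psi_0\le y/s_*$. Consider the positive, translation invariant operator
\[
\mathcal MF(\tau)\equiv C_0\Lambda\sum_{k\ge1}\Lambda^k\,\E\Big[\one_{E_k}\int_{-2}^{\Sigma_k}F(\tau+r)\,dr\Big].
\]
On $E_k$ we have $\Sigma_k>1$, so $\int_{-2}^{\Sigma_k}y(\tau+r)\,dr\le3I_\tau(\Sigma_k)$. By \eqref{4.1},
\[
\mathcal M\Psi_0\le\frac{6C_0\Lambda^2}{s_*}\sum_{k\ge1}k\Lambda^k(9C_0\eps)^{k/3}\,\Psi_0\le\frac12\Psi_0
\]
when $\eps$ is small enough. This fixes $\eps$. The function $\Psi\equiv\sum_{j\ge0}\mathcal M^j\Psi_0$ is then non-decreasing, with $\Psi_0\le\Psi\le2\Psi_0$ and $\Psi=\Psi_0+\mathcal M\Psi$.

For a path $\omega$, let $\E_\omega$ be the expectation when $X^0=\omega$ and $X$ continues as the diffusion after time $1$. Define
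\[
G(\tau,\omega)\equiv\sum_{k\ge1}\Lambda^k\,\E_\omega\big[\one_{E_k}\big(\Psi(\tau+\Sigma_k)-\Psi(\tau-1)\big)\big]\ge0,\qquad\bar G(\tau)\equiv\E\,G(\tau,X^0).
\]
We claim that
\begin{equation}\label{4.2}
\Psi(\tau)\ge S_3(\Psi(\tau-1))+C_0\Lambda\,\bar G(\tau-1)\qquad\text{for }\tau<0.
\end{equation}
First, monotonicity of $\Psi$ gives
\[
\int_{-2}^{\Sigma_k}\big(\Psi(\tau+r)-\Psi(\tau-1+r)\big)\,dr\ge\Psi(\tau-1+\Sigma_k)-\Psi(\tau-2),
\]
and so $\mathcal M\Psi(\tau)-\mathcal M\Psi(\tau-1)\ge C_0\Lambda\bar G(\tau-1)$. Second, $a\equiv\Psi(\tau-1)$ is at most $y(\tau-1)/\Lambda$. Hence $S_r(a)\le y(\tau-1)\le s_*$ for $r\in[0,3]$. As $f$ is non-decreasing on $[0,s_*]$,
\[
S_3(a)-a\le3f(y(\tau-1))\le\frac3\kappa\big(y(\tau)-y(\tau-1)\big)=\Psi_0(\tau)-\Psi_0(\tau-1).
\]
Adding the two estimates proves \eqref{4.2}.
\smallskip

{\it Step 3: comparison with the front.} Let
\[
W(\tau,\omega)\equiv T\big(\tau+\xi(\omega)/c,\,\omega(1)\big)=V\big(\tau+\eta(\omega)/c,\,\omega(1)\big).
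\]
This function is increasing in $\tau$. It tends to $0$ and $1$ as $\tau\to-\infty$ and $\tau\to\infty$, uniformly in $\omega$. Since $\inf\Psi>0$ and $\Psi\ge1$ on $[0,\infty)$, after shifting $T$ in time we may assume that
\begin{equation}\label{4.3}
W(\tau,\omega)\le\Psi(\tau)+G(\tau,\omega)\qquad\text{for all }\tau,\omega.
\end{equation}
We will show that \eqref{4.3} then also holds with $W(\tau+1,\omega)$ on the left. This is clear for $\tau\ge0$, so let $\tau<0$ and $a\equiv\Psi(\tau-1)<1$.

Extend $f$ by zero outside $[0,1]$. For any $t_0$, the function
\[
(r,x)\mapsto S_r(a)+e^{Lr}\,\E_x\big(T(t_0,X_r)-a\big)_+
\]
is a supersolution of \eqref{1.1} that lies above $T(t_0,\cdot)$ at $r=0$. The comparison principle with $r=3$ and $x=\omega(1)$ gives
\begin{equation}\label{4.4}
W(\tau+1,\omega)\le S_3(a)+\Lambda\,\E_\omega\big(W(\tau-2+\zeta_0,X^3)-a\big)_+.
\end{equation}
On $\{\zeta_0\le1\}$, monotonicity of $W$ and \eqref{4.3} bound the positive part by $G(\tau-1,X^3)$. As $G$ is invariant under integer shifts of the path, \eqref{2.1} gives $\E_\omega G(\tau-1,X^3)\le C_0\bar G(\tau-1)$. On $\{\zeta_0>1\}$, the positive part is at most
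\[
\Psi(\tau+\zeta_0)-\Psi(\tau-1)+G(\tau+\zeta_0,X^3).
\]
By the Markov property and $\Psi(\tau+\zeta_0-1)\ge\Psi(\tau-1)$, the contribution of this event to the right side of \eqref{4.4} is at most
\[
\sum_{k\ge0}\Lambda^{k+1}\,\E_\omega\big[\one_{E_{k+1}}\big(\Psi(\tau+\Sigma_{k+1})-\Psi(\tau-1)\big)\big]=G(\tau,\omega).
\]
Now \eqref{4.2} yields $W(\tau+1,\omega)\le\Psi(\tau)+G(\tau,\omega)$, as claimed.

Iterating, we get $W(\tau+j,\omega)\le\Psi(\tau)+G(\tau,\omega)$ for all $j\ge0$, and therefore $1\le\Psi(\tau)+\bar G(\tau)$ for all $\tau$. But \eqref{4.2} gives $\Psi(-2)+\bar G(-2)\le\Psi(-1)\le s_*/\Lambda<1$, a contradiction.
\end{proof}

\section{Effective Diffusivity and Strong Flows}\label{S5}

\begin{proof}[Proof of Corollary \ref{C.1.3}]
Lemma \ref{L.2.2} gives $\ell_e(u)\le2\sqrt{D_e(u)}$, which proves the second inequality in each part. Let $q\equiv\frac p{p-1}$. By monotonicity of the speed in $f$, we may assume in both parts that $f$ is a positive multiple of $s^p$ near $0$.

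In (i) we have $q\le2$. The upper bound in \eqref{1.7}, Lemma \ref{L.2.3}(ii), and H\"older's inequality give
\[
\ce(u,f)\le C(\E|Z_1|^q)^{1/q}\le C(\E|Z_1|)^{1-2/p}(\E Z_1^2)^{1/p}.
\]
Lemma \ref{L.2.2} finishes the proof.

In (ii) we have $q>2$. Replacing $e$ by $-e$ changes the sign of $\Zmed$. So Theorem \ref{T.1.2}(i) and Lemma \ref{L.2.3}(iii) show that
\[
\Prob(|\Zmed|>r)\le(K/r)^q,\qquad K\equiv C\big(\ce(u,f)+c^*_{-e}(u,f)\big).
\]
Lemma \ref{L.3.2}(ii) and Theorem \ref{T.1.1}, applied to a fixed ignition reaction, give $\E|\Zmed|\le C\ell_e(u)$. Hence, by Lemma \ref{L.2.2}, for any $R>0$ we have
\[
D_e(u)\le3\,\E(\Zmed)^2\le C\big(R\,\ell_e(u)+K^qR^{2-q}\big).
\]
The choice $R^{q-1}=K^q/\ell_e(u)$ gives $D_e(u)\le C\ell_e(u)^{2-p}K^p$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.1.4}]
(i) Let $X$ be the tracer for $Au$. We work with functions satisfying \eqref{1.9}, using the norm and inner product of $L^2(\Gamma)$. Integration by parts in $x$ produces no boundary terms, because the contributions of opposite faces of $Q$ cancel after a shift in $t$.

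Let $v$ be such a function, with $v,\nabla v\in L^2(\Gamma)$ and $u\cdot\nabla v=0$. Then $v_r(t,x)\equiv\E_xv(t,X_r)$ solves $\partial_rv_r+Au\cdot\nabla v_r=\Delta v_r$, so
\[
\frac d{dr}\|v_r\|^2=-2\|\nabla v_r\|^2,\qquad\frac d{dr}\langle v,v_r\rangle=-\langle\nabla v,\nabla v_r\rangle.
\]
Therefore $0\le\|v_1-v\|^2\le\|\nabla v\|^2-\int_0^1\|\nabla v_r\|^2dr$. Using also stationarity, we find
\begin{equation}\label{5.1}
\int_\R\E|v(t,X_1)-v(t,X_0)|^2dt=2\langle v,v-v_1\rangle=2\int_0^1\langle\nabla v,\nabla v_r\rangle\,dr\le2\|\nabla v\|^2.
\end{equation}

Now let $w$ be a barrier and $N>0$. Take $v(t,x)\equiv w(t,x)-w(t-N,x)$, and let $\tilde v$ be the indicator of $\{0<t-x\cdot e\le N\}$. Then $\|\nabla v\|\le2\|\nabla w\|$ and $\|v-\tilde v\|\le2\|w-\one_{\{t>x\cdot e\}}\|$. With $\tilde v$ in place of $v$, the left side of \eqref{5.1} equals $2\E\min\{|Z_1|,N\}$. The triangle inequality gives
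\[
\big(2\E\min\{|Z_1|,N\}\big)^{1/2}\le\sqrt2\,\|\nabla v\|+2\|v-\tilde v\|,
\]
which is bounded independently of $A$ and $N$. Let $N\to\infty$ and apply Theorem \ref{T.1.1}.

(ii) We use a compactness argument like that in \cite[Proposition 1.2]{RZ}. We may assume that $f$ is an ignition reaction. Suppose that $c_j\equiv\ce(A_ju,f)$ is bounded for some $A_j\to\infty$, and let $T_j$ be the corresponding fronts. Fix $[s_1,s_2]\subseteq(\theta,1)$ and a smooth non-decreasing $\gamma$ that equals $0$ on $[0,s_1]$ and $1$ on $[s_2,1]$. With $a_j$ from Lemma \ref{L.3.2}(i), set
\[
w_j(t,x)\equiv\gamma\big(T_j(a_j+t/c_j,x)\big).
\]
These functions satisfy \eqref{1.9}. By \eqref{3.1} and Lemma \ref{L.3.2}(i),
\[
\|\nabla w_j\|^2+\|w_j-\one_{\{t>x\cdot e\}}\|^2\le Cc_j.
\]
Moreover,
\[
c_j\partial_tw_j+A_ju\cdot\nabla w_j-\Delta w_j=\gamma'(T_j)f(T_j)-\gamma''(T_j)|\nabla T_j|^2,
\]
and by \eqref{3.1} the right side has $L^1(\Gamma)$ norm at most $Cc_j$. Dividing by $A_j$, we see that any weak limit point $w$ of the $w_j$ satisfies $u\cdot\nabla w=0$. Thus $w$ is a barrier.
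\end{proof}

\section{A Counterexample in 3D}\label{S6}

The flow will live in infinitely many chains of very thin closed tubes. Each chain conducts heat at a rate of order one, but the chains are less and less likely to be visited by the tracer.

\begin{proof}[Proof of Theorem \ref{T.1.5}]
It suffices to find a smooth symmetric flow in $\R^3$ that has a barrier, and for which \eqref{1.8} has no $H^1$ solution. Indeed, then $\ell_e(Au)$ is bounded by Theorem \ref{T.1.4}(i), and $D_e(Au)\to\infty$ by \cite[Proposition 1.2]{RZ}. Neither quantity changes when $u$ is extended trivially to $\R^d$. Symmetry gives $\ce=c^*_{-e}$, so (i)--(iii) follow from Theorem \ref{T.1.1} and Corollary \ref{C.1.3}.
\smallskip

{\it The flow.} For $k\ge2$ let
\[
z_k\equiv2^{-k},\qquad r_k\equiv2^{-k}/10,\qquad R_k\equiv r_k\exp(-4^k).
\]
The layers $\{|x_3-z_k|<r_k\}$ are disjoint. Choose a smooth convex closed curve $\gamma_k$ in the rectangle $[2R_k,\frac12-2R_k]\times[\frac14,\frac34]\times\{z_k\}$, with curvature at most $20$, that contains the two segments
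\[
x_1\in\{2R_k,\tfrac12-2R_k\},\qquad\tfrac38\le x_2\le\tfrac58,\qquad x_3=z_k.
\]
Let $d_k(x_1,x_2)$ be the signed planar distance to $\gamma_k$. Fix a smooth $b$ that is positive on $[0,1)$ and vanishes on $[1,\infty)$, and put
\[
u_k\equiv\eps_k\,b\big(R_k^{-2}(d_k^2+(x_3-z_k)^2)\big)\,(-\partial_2d_k,\partial_1d_k,0),
\]
with $\eps_k>0$ so small that $\|u_k\|_{C^k}\le2^{-k}$. This field is divergence-free and compactly supported, and so it has mean zero. It is non-zero exactly in the tube of radius $R_k$ around $\gamma_k$. Its streamlines there are the closed curves on which $d_k$ and $x_3$ are constant.

Let $u$ be the sum of the $u_k$, extended by reflection across $x_1=0$ and by periodicity. On $\R\times\T^2$, each slab $\frac j2<x_1<\frac{j+1}2$ then contains one copy $N_{k,j}$ of the $k$th tube. Let $\rho_k$ be the distance to the union of all the copies of $\gamma_k$. Note that $|\{\rho_k<\rho\}\cap Q|\le C\rho^2$ for $\rho\le r_k$.
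\smallskip

{\it There is no solution of \eqref{1.8}.} Suppose that $\phi\in H^1(\T^3)$ is one. Then $F\equiv x_1-\phi$ is constant on almost every streamline in each tube. Fix $k$. The two segments above are the axes of two straight parts of each $N_{k,j}$, which are cylinders of radius $R_k$ and length $\frac14$. Streamlines match the cross-sections of these cylinders by a reflection, so $F$ has the same average $m_j$ over both.

Since $m_2=m_0+1$, we have $|m_{j+1}-m_j|\ge\frac12$ for $j=0$ or $j=1$. Translation by $4R_ke_1$ maps the right cylinder $U$ of $N_{k,j}$ onto the left cylinder of $N_{k,j+1}$. Hence
\[
\frac14\le\frac1{|U|}\int_U|F(x+4R_ke_1)-F(x)|^2dx\le\frac{64}\pi\int_{\T^3\cap\{|x_3-z_k|<R_k\}}|\nabla F|^2dx.
\]
Summing over $k$ contradicts $\nabla F\in L^2(\T^3)$.
\smallskip

{\it There is a barrier.} Let $m(x_1)\equiv\frac{2j+1}4$ for $\frac j2\le x_1<\frac{j+1}2$, and define
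\[
\sigma_k\equiv x_1+\min\{1,(2-\rho_k/R_k)_+\}\,(m(x_1)-x_1),\qquad\psi_k\equiv\min\{1,4^{-k}\ln_+(r_k/\rho_k)\}.
\]
The function $\sigma_k$ is Lipschitz because $\rho_k\ge2R_k$ when $x_1\in\frac12\Z$. It is constant on each $N_{k,j}$, and $\sigma_k-x_1$ is periodic and bounded by $\frac14$. The function $\psi_k$ is periodic, equals $1$ on each $N_{k,j}$, and vanishes outside the $k$th layer. The volume bound above gives
\[
\int_Q|\nabla\sigma_k|^2dx\le C,\qquad\int_Q\big(\psi_k^2+|\nabla\psi_k|^2\big)dx\le C4^{-k}.
\]
With $g(t)\equiv\min\{1,t_+\}$, let
\[
w(t,x)\equiv g(t-x_1)+\sum_{k\ge2}\psi_k(x)\Big[g\big(2^{-k}(t-\sigma_k(x))\big)-g(t-x_1)\Big].
\]
The terms of the sum have disjoint supports, and $w$ satisfies \eqref{1.9}. It is constant in $x$ on each tube, so $u\cdot\nabla w=0$. The $k$th bracket is bounded by $1$ and vanishes unless $|t-x_1|\le2^k+1$. Therefore the squared $L^2(\Gamma)$ norms of the $k$th term and of its gradient are at most
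\[
C2^k\int_Q\big(\psi_k^2+|\nabla\psi_k|^2+4^{-k}|\nabla\sigma_k|^2\big)dx\le C2^{-k}.
\]
These bounds are summable, so $w$ is a barrier.
\end{proof}

\end{document}
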